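\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem{question}{Question}
\newtheorem{problem}[question]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cut}{cut}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Hb}{\mathcal{H}}
\newcommand{\HI}{\mathcal{HI}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}

\title{Generating handlebody Torelli groups with finitely many elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the intersection of the handlebody group with the Torelli group is finitely generated in every genus $g\geq 3$, and that the least number of generators is $7\binom{g+1}{3}-1$. We also show that the intersection of the handlebody group with the Johnson kernel is finitely generated for $g\geq 4$.
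\end{abstract}

\maketitle

\section{Introduction}

In this paper, we construct finite generating sets for Torelli subgroups of handlebody groups. Let $V_g$ be a handlebody of genus $g$ with boundary $S_g$. The \emph{handlebody group} $\Hb_g\leq\Mod(S_g)$ consists of the mapping classes that extend over $V_g$, and the \emph{Torelli group} $\I(S_g)$ consists of those that act trivially on $H_1(S_g;\Z)$. Our main result concerns the \emph{handlebody Torelli group} $\HI_g=\Hb_g\cap\I(S_g)$. The \emph{rank} of a group is the least size of a generating set.

\begin{theorem}\label{thm:main}
Let $g\geq 3$. Then $\HI_g$ is finitely generated, and its rank is $7\binom{g+1}{3}-1$.
\end{theorem}

For example, $\HI_3$ has rank $27$ and $\HI_4$ has rank $69$. The bound on $g$ is sharp, since $\HI_2$ is not finitely generated. Finite generation comes from a structural statement, Theorem \ref{thm:structure}: the group $\HI_g$ is generated by the Torelli elements obtained by dragging the two feet of one of $g$ fixed $1$-handles.

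We deduce results for several related groups. Let $\HI_g^1$ and $\HI_{g,*}$ be the preimages of $\HI_g$ in the mapping class groups of $S_g$ relative to a disk and to a point. Let $\mathcal K_g\leq \I(S_g)$ be the Johnson kernel.

\begin{theorem}\label{thm:related}
Let $g\geq 3$. Then $\HI_g^1$ has rank $7\binom{g+1}{3}+2g$ and $\HI_{g,*}$ has rank $7\binom{g+1}{3}+2g-1$. Also, the kernel of the action of $\Hb_g$ on $H_1(V_g;\Z)$ is finitely generated.
\end{theorem}

\begin{theorem}\label{thm:kernel}
Let $g\geq 4$. Then $\Hb_g\cap\mathcal K_g$ is finitely generated.
\end{theorem}

\subsection*{Outline of the paper}
Part of our argument resembles the scheme that Lanier \cite{Lanier} used to generate $\Mod(S_g)$ by elements of a fixed finite order. There, the lantern relation writes a Dehn twist as a product of three differences of twists. The change of coordinates principle places these differences in a given subgroup, and one then chases a standard finite set of curves. The Torelli group is torsion-free, so Lanier's rotations are not available to us. We move curves instead by dragging a handle around the surface.

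In Section 2 we attach a subgroup $K(\alpha)\leq\HI_g$ to each nonseparating meridian $\alpha$. The lantern argument is in Section 3. In Section 4 we chase the Lickorish curves and obtain a criterion for a subgroup to contain $K(\alpha)$. We use it in Section 5 to prove finite generation, and again in Section 6 to compute the rank. Theorems \ref{thm:related} and \ref{thm:kernel} are proved in Section 7, and Section 8 lists some questions.

\subsection*{Background and prior results for $\HI_g$}
The group $\HI_g$ measures part of the ambiguity in describing a homology $3$-sphere by a gluing map in the Torelli group. It appears in this role in the work of Morita \cite{Morita} and Pitsch \cite{Pitsch}; see also Birman's problem list \cite{Birman}. Pitsch gave an infinite generating set, and Omori \cite{Omori} showed for $g\geq 3$ that the conjugates in $\Hb_g$ of a single bounding pair map generate. These are the closest earlier results. To our knowledge, finite generation of $\HI_g$ has remained open for every $g\geq 3$.

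Nearby groups behave in both ways. Suzuki \cite{Suzuki} showed that $\Hb_g$ is finitely generated. Luft \cite{Luft} showed that the kernel of $\Hb_g\to\Out(\pi_1V_g)$ is generated by twists about meridians, and McCullough \cite{McCullough} showed that this kernel is not finitely generated for $g\geq 2$. Hensel \cite{Hensel} surveys the subject.

\subsection*{Background and prior results for other groups}
Johnson \cite{JohnsonFG} proved that $\I(S_g)$ is finitely generated for $g\geq 3$, by showing that a candidate subgroup is normal. Our proof has the same overall shape. Putman \cite{Putman} found generating sets of size cubic in $g$ by studying curve stabilizers, and Stylianakis \cite{Stylianakis} treated surfaces with two boundary components. Putman's argument uses the whole Torelli group of the complement of a handle, which does not lie in $\Hb_g$. The point of our Proposition \ref{prop:criterion} is that it takes place inside a surface braid group, and so is compatible with any handlebody.

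The use of the lantern relation to write a twist as a product of differences goes back to Johnson \cite{JohnsonBP}. It reached \cite{Lanier} through the work of Luo \cite{Luo} and of Brendle and Farb \cite{BF}. Ershov and He \cite{EH} and Church, Ershov, and Putman \cite{CEP} proved that $\mathcal K_g$ is finitely generated, for $g\geq 12$ and $g\geq 4$ respectively. We deduce Theorem \ref{thm:kernel} from Theorem \ref{thm:main} by the method of \cite{CEP}.

\section{Constructing elements of $\HI_g$}

In this section we define the groups $K(\alpha)$ and describe them as groups of braids. We use the change of coordinates principle and the Birman exact sequences freely; see \cite{Primer}.

Curves are simple and closed, and $T_c$ is the Dehn twist about $c$. A \emph{meridian} is a curve in $S_g$ that bounds a disk in $V_g$. A \emph{dual pair} $(a,b)$ consists of two curves that cross exactly once. Its regular neighborhood is a \emph{handle}, and its \emph{diagonals} are the two curves $T_a^{\pm1}(b)=T_b^{\mp1}(a)$. A \emph{basis} of a closed surface of genus $h$ consists of $h$ disjoint dual pairs.

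Let $\alpha$ be a nonseparating curve in a closed oriented surface $S$. Cut along $\alpha$ and cap with two disks, called \emph{spots}, to obtain a closed surface $S_\alpha$. There is a homomorphism $\cut_\alpha$ from the stabilizer of the oriented curve $\alpha$ to $\Mod(S_\alpha)$. It takes Torelli elements to Torelli elements. Its kernel consists of the classes obtained by dragging the spots around $S_\alpha$ and back to their places. Set
\[
K(\alpha)=K_S(\alpha)=\I(S)\cap\ker(\cut_\alpha).
\]
If $\alpha$ is a meridian, then dragging the spots extends over $V_g$, and so $K(\alpha)\leq\HI_g$.

\begin{lemma}\label{lem:lift}
Let $\beta_1,\dots,\beta_r$ be curves disjoint from $\alpha$, with each $S\setminus(\alpha\cup\beta_j)$ connected. Suppose that $f\in\I(S)$ fixes $\alpha$ and that $\cut_\alpha(f)$ lies in the group generated by the $K_{S_\alpha}(\beta_j)$. Then $f\in\langle K(\alpha),K(\beta_1),\dots,K(\beta_r)\rangle$.
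\end{lemma}

\begin{proof}
It suffices to lift each $u\in K_{S_\alpha}(\beta_j)$ to an element of $K(\beta_j)$ that fixes $\alpha$. Choose a disk $D\subset S_\alpha\setminus\beta_j$ containing both spots of $\alpha$. The class $u$ is obtained by dragging the spots of $\beta_j$, and by general position we may drag them in the complement of $D$. The resulting homeomorphism of $S_\alpha\setminus D$ acts trivially on $H_1(S_\alpha\setminus D)=H_1(S_\alpha)$. Its extension to $S$ by the identity is the required lift.
\end{proof}

Induction on $r$ gives the following consequence.

\begin{lemma}\label{lem:surgery}
Let $\alpha_1,\dots,\alpha_r$ be disjoint curves with connected complement. Suppose that $f\in\I(S)$ fixes each $\alpha_i$ and becomes trivial after cutting and capping along all of them. Then $f\in\langle K(\alpha_1),\dots,K(\alpha_r)\rangle$. \qed
\end{lemma}

From now on $S=S_g$ with $g\geq3$. Write $\Sigma=S_\alpha$, let $h=g-1$ be its genus, and let $p$ and $q$ be the centers of the spots. Let $P$ be the kernel of $\Mod(\Sigma,p,q)\to\Mod(\Sigma)$, where $p$ and $q$ are fixed individually. This is the pure braid group of $\Sigma$ on two strands. Forgetting $q$ gives a surjection
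\[
\rho\colon P\longrightarrow\pi=\pi_1(\Sigma,p),
\]
whose kernel $F\cong\pi_1(\Sigma\setminus p,q)$ consists of the point pushes of $q$.

An \emph{arc} is an embedded path from $p$ to $q$. For an arc $\eta$, let $\Pi(\eta)$ be its stabilizer in $P$, and let $t_\eta$ be the twist about the boundary of a disk neighborhood of $\eta$. The group $\Pi(\eta)$ is the disk-pushing group of this disk, so there is a central extension
\[
1\longrightarrow\langle t_\eta\rangle\longrightarrow\Pi(\eta)\xrightarrow{\ \rho\ }\pi\longrightarrow1.
\]
If an annulus with core $c$ and boundary curves $c',c''$ contains $\eta$ in its interior, we call $T_{c'}T_{c''}^{-1}$ a \emph{push of $\eta$ along $c$}. It lies in $\Pi(\eta)$, and $\rho$ takes it to a loop going once around the annulus. By change of coordinates, pushes of $\eta$ along curves that are isotopic in $\Sigma$ are conjugate in $\Pi(\eta)$, up to inversion.

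\begin{lemma}\label{lem:braid}
Collapsing the spots to $p$ and $q$ identifies $K(\alpha)$ with the normal closure of $\Pi(\eta)$ in $P$. This group contains $[F,F]$.
\end{lemma}

\begin{proof}
Collapsing maps $\ker(\cut_\alpha)$ onto $P$ with kernel $\langle T_\alpha\rangle$, which meets $\I(S)$ trivially. So $K(\alpha)$ embeds as a normal subgroup of $P$. Read in $S$, the element $t_\eta$ is a separating twist and a push of $\eta$ along a nonseparating curve is a bounding pair map. Hence $\Pi(\eta)\leq K(\alpha)$.

Let $\delta\colon P\to H_1(\Sigma)$ record the difference of the classes traced by $q$ and $p$. If $b$ crosses $\alpha$ once and $f\in\ker(\cut_\alpha)$, then $f_*[b]-[b]$ projects to $\pm\delta(f)$ in $[\alpha]^\perp/[\alpha]=H_1(\Sigma)$. Hence $K(\alpha)\leq\ker\delta$. Finally, $P=F\cdot\Pi(\eta)$, and $\Pi(\eta)$ induces every inner automorphism of $F/\langle\!\langle t_\eta\rangle\!\rangle\cong\pi$. So the quotient of $P$ by the normal closure of $\Pi(\eta)$ is an abelian quotient of $F$. Since $\delta$ restricts to the abelianization of $F$, this normal closure equals $\ker\delta$.
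\end{proof}

\section{Building a Dehn twist}

In this section we give conditions under which a subgroup of $P$ contains a twist $t_\zeta$. Fix a subgroup $Q\leq P$. Call an arc $\zeta$ \emph{good} if $\Pi(\zeta)\leq Q$, and set
\[
E(\zeta)=\rho(Q\cap\Pi(\zeta)).
\]
Thus $\zeta$ is good exactly when $E(\zeta)=\pi$ and $t_\zeta\in Q$.

We call two arcs \emph{disjoint} if they meet only at $p$ and $q$. For disjoint arcs $\zeta$ and $\xi$, let $B(\zeta,\xi)$ be the difference of the boundary twists of an annular neighborhood of $\zeta\cup\xi$, taken in either order. It is a push of $\zeta$ and also a push of $\xi$. Therefore
\begin{equation}\label{eq:share}
\text{if $\xi$ is good, then $B(\zeta,\xi)\in Q$ and $\xi\zeta^{-1}\in E(\zeta)$.}
\end{equation}

Now fix a good arc $\eta$. An arc $\zeta$ \emph{represents} an oriented nonseparating curve $c$ if it is disjoint from $\eta$ and $\zeta\eta^{-1}$ is isotopic to $c$ in the closed surface $\Sigma$. By change of coordinates, the arcs that represent $c$ form one orbit of $\Pi(\eta)\leq Q$. So we may call $c$ \emph{good} if $\zeta$ is good, and \emph{spanning} if $E(\zeta)=\pi$. An unoriented curve is \emph{half-good} if at least one of its orientations is good. These notions are relative to $\eta$.

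\begin{lemma}\label{lem:theta}
Let $\zeta$ represent $c$, and realize $c$ as $\zeta\eta^{-1}$. Let $y$ be an oriented nonseparating curve, and suppose that one of the following holds:
\begin{itemize}
\item[(a)] $y$ crosses $c$ exactly once;
\item[(b)] $y$ misses $c$, and $\tau$ is an embedded path from $c$ to $y$, with interior missing both, that joins the left side of one to the right side of the other.
\end{itemize}
Then $y$ is represented by an arc $\xi$ disjoint from $\zeta$. In case (b), the curve $\zeta\cup\xi$ is the band sum of $c$ and $y$ along $\tau$. If $y$ is good, then $E(\zeta)$ contains the loop that goes from $p$ along $c$ (and $\tau$), around $y$, and back.
\end{lemma}

\begin{proof}
In case (a), slide the crossing along $c$ into $\eta$ and stretch it, so that $y$ joins $c$ at $q$, follows $\eta$ back to $p$, and leaves on the other side. In case (b), pull a finger of $y$ along $\tau$ and then alongside $c$, and lay its tip on $\eta$. The condition on sides says that $y$ now runs along $\eta$ in the same direction as $c$. In both cases let $\xi$ be the remainder of $y$. If $y$ is good, then $E(\zeta)$ contains $\xi\zeta^{-1}$ and $\zeta\eta^{-1}$ by \eqref{eq:share}, and hence contains $\xi\eta^{-1}$.
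\end{proof}

Note that if the crossing or the start of $\tau$ already lies on $\eta$, then $\xi$ stays close to $y\cup\tau\cup\eta$. In the next lemma, a \emph{chain} is a sequence of curves in which consecutive curves cross once and all other pairs are disjoint.

\begin{lemma}\label{lem:span}
Suppose that $c$ belongs to a basis, or that there are a chain $d,c,y,y'$ and $h-2$ dual pairs that miss the chain and each other. If all of these curves other than $c$ are half-good, then both orientations of $c$ are spanning.
\end{lemma}

\begin{proof}
In the first case let $d$ be the partner of $c$. Let $\zeta$ represent either orientation of $c$. By \eqref{eq:share} and Lemma \ref{lem:theta}(a), the group $E(\zeta)$ contains the loops around $c$ and $d$, and in the second case the loop around $y$.

Let $x$ be one of the remaining curves, with a good orientation. Let $\tau$ be an embedded path from $c$ to $x$ whose interior misses $c\cup d\cup x$. We claim that the loop around $x$ determined by $\tau$ lies in $E(\zeta)$. If $\tau$ satisfies the condition on sides, this is Lemma \ref{lem:theta}(b). If not, start on the other side of $c$, run parallel to $d$ and then to $c$ until reaching $\tau$, and continue along $\tau$. The new path satisfies the condition, and the loop has only been conjugated by an element of $\langle c,d\rangle\leq E(\zeta)$. This proves the claim.

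Join $c$ to each of the other components of the configuration by disjoint paths. The resulting graph has a disk as its complement. Its fundamental group is generated by loops of the kinds just considered, where for $y'$ we take $\tau$ inside $y$. Hence $E(\zeta)=\pi$.
\end{proof}

The next lemma is an analogue of \cite[Lemma 3.1]{Lanier}.

\begin{lemma}\label{lem:lantern}
Let $x,y,z$ be nonseparating curves that bound a pair of pants in $\Sigma$. Orient $x$ and $z$ so that the pair of pants lies to the left of one and to the right of the other. If $x$ is good, $y$ is half-good, and $z$ is spanning, then $z$ is good.
\end{lemma}

\begin{proof}
Let $\zeta$ represent $z$. The group $\Pi(\zeta)$ is generated by $Q\cap\Pi(\zeta)$ and the central element $t_\zeta$, so $Q\cap\Pi(\zeta)$ is normal in $\Pi(\zeta)$. Thus if one push of $\zeta$ along a curve lies in $Q$, then all pushes of $\zeta$ along isotopic curves do. Call such a curve \emph{available}.

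The curve $z$ is available, because $B(\zeta,\eta)\in Q$. The curve $y$ is the band sum of $z$ and $x$ inside the pair of pants, so it is available by Lemma \ref{lem:theta}(b) and \eqref{eq:share}.

The complement of $y\cup z$ is connected, since otherwise $[x]$ would be $0$ or $\pm2[z]$. Give $y$ a good orientation and choose a path from the left side of $z$ to the right side of $y$. The band sum $w$ along this path is available for the same reason as before.

The curves $z,y,w$ bound a pair of pants, which we move by an isotopy so that it contains $\zeta$. Removing a neighborhood of $\zeta$ leaves a sphere with four boundary components. The lantern relation there has the form
\[
t_\zeta=(T_{z'}T_z^{-1})(T_{y'}T_y^{-1})(T_{w'}T_w^{-1})
\]
for suitable curves $z',y',w'$, and the factors are pushes of $\zeta$ along $z$, $y$, and $w$. So $t_\zeta\in Q$.
\end{proof}

\section{Generating $K(\alpha)$}

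We keep the notation of Section 3. Call a basis of $\Sigma$ \emph{complete} if its curves are half-good and one of its pairs has a half-good diagonal. In this section we prove the following criterion.

\begin{proposition}\label{prop:criterion}
Suppose that $Q\leq P$ has a good arc $\eta$ and a complete basis relative to $\eta$. Then $Q$ contains $K(\alpha)$. In particular, $K(\alpha)$ is generated by $2h+2$ groups of the form $\Pi(\zeta)$, and so is finitely generated.
\end{proposition}

Every basis $(a_1,b_1),\dots,(a_h,b_h)$ extends to a system of Lickorish curves by adding curves $c_1,\dots,c_{h-1}$. Here $a_k,b_k,c_k,b_{k+1},a_{k+1}$ is a chain that misses the other pairs, and $a_k,c_k,a_{k+1}$ bound a pair of pants. The twists about the $3h-1$ Lickorish curves generate $\Mod(\Sigma)$ \cite{Lickorish}.

\begin{lemma}\label{lem:hexagon}
The image of a complete basis under the twist about one of its Lickorish curves, or under the inverse twist, is complete.
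\end{lemma}

\begin{proof}
Fix $k$, and suppose that pair $k$ or pair $k+1$ has a half-good diagonal. Mark six points $1,\dots,6$ in order on the equator of a sphere, and take the double cover branched over them. We may identify $\Sigma$ with this surface of genus two after replacing a small disk over the north pole by a subsurface containing the other $h-2$ pairs.

An embedded path between two branch points lifts to a curve. Write $12,23,\dots,61$ for the lifts of the six segments of the equator. We arrange that
\[
(a_k,b_k,c_k,b_{k+1},a_{k+1})=(12,23,34,45,56).
\]
For $j=i+2$ or $j=i+3$ modulo $6$, write $ij^+$ and $ij^-$ for the lifts of the paths that run forward from $i$ to $j$ just north and just south of the equator. Call these curves \emph{short} if $j=i+2$ and \emph{long} if $j=i+3$. The diagonals of pairs $k$ and $k+1$ are $13^\pm$ and $46^\pm$.

Four paths that form an embedded path through five branch points lift to a chain. Three disjoint paths lift to curves that cut the double cover into two pairs of pants, and one of these misses the replaced disk. So by Lemmas \ref{lem:span} and \ref{lem:lantern}, the first curve in each row below is half-good as soon as the other curves in that row are.
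\[
\begin{array}{c|c|c}
\text{curve}&\text{chain}&\text{bounds a pair of pants with}\\ \hline
34&23,\ 34,\ 45,\ 56&12,\ 56\\
61&56,\ 61,\ 12,\ 23&23,\ 45\\
25^\pm&12,\ 25^\pm,\ 45,\ 34&34,\ 61\\
24^\mp&12,\ 24^\mp,\ 45,\ 56&13^\pm,\ 56\\
46^\pm&34,\ 46^\pm,\ 61,\ 12&13^\pm,\ 25^\mp
\end{array}
\]
The rows remain valid when the labels are rotated. The first two rows show that all six equatorial curves are half-good, and the third then gives all long curves. The fourth row links the twelve short curves into two cycles of length six, one through $13^+$ and $46^-$ and the other through $13^-$ and $46^+$. The fifth row leads from each cycle to the other. One short curve is half-good by assumption, so all of them are.

Applying this for successive values of $k$ shows that both diagonals of every pair are half-good, and that the conclusions above hold for all $k$.

A twist about $a_k$ or $b_k$ replaces one curve of the basis by a diagonal, and the replaced curve is a diagonal of the new pair. So the new basis is complete. The twist $T_{c_k}^{\pm1}$ covers a half twist exchanging $3$ and $4$. For a suitable sign $\epsilon$, it takes $23$ to $24^\epsilon$, takes $45$ to $35^{-\epsilon}$, and takes the diagonal $13^\epsilon$ to $14^\epsilon$. It fixes the other curves of the basis. Again the new basis is complete.
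\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
By Lemma \ref{lem:hexagon} and induction on word length in the Lickorish twists, every basis is complete. Hence every nonseparating curve is half-good, and by Lemma \ref{lem:span} all of their orientations are spanning.

Any nonseparating curve $x$ bounds a pair of pants with two nonseparating curves $y$ and $z$. Mark the boundary orientations with $+$ and their reverses with $-$. If $x^\pm$ is good, then Lemma \ref{lem:lantern} shows in turn that $y^\mp$, $z^\pm$, and $x^\mp$ are good. So every oriented nonseparating curve is good relative to $\eta$. Call a good arc with this property \emph{saturated}.

We claim that if $\eta$ is saturated and $\zeta$ represents a nonseparating curve $c$, then $\zeta$ is saturated. Certainly $\zeta$ is good. Choose a basis containing $c$, and a diagonal of a pair that does not contain $c$. Relative to $\zeta$, the curve $c$ is half-good, as $\eta$ represents it. Let $y$ be any other chosen curve. Lemma \ref{lem:theta}, with $\eta$ and $\zeta$ exchanged, gives an arc $\xi$ that represents an orientation of $y$ relative to $\zeta$ and is disjoint from $\eta$. The curve $\eta\cup\xi$ has homology class $\pm[y]\pm[c]\neq0$, so $\xi$ is good. Thus the basis is complete relative to $\zeta$, and the claim follows from the preceding paragraphs.

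The group $F$ is generated by pushes $w$ of $q$ along nonseparating simple loops that meet $\eta$ only at $q$. Each arc $w^{\pm1}(\eta)$ is isotopic to one that represents a nonseparating curve. By the claim, if $f(\eta)$ is saturated then so is $fw^{\pm1}(\eta)$. Hence $f(\eta)$ is good for all $f\in F$, and so for all $f\in P=F\cdot\Pi(\eta)$. Now apply Lemma \ref{lem:braid}.
\end{proof}

\section{Generating $\HI_g$ with finitely many elements}

A \emph{cut system} is a set of $g$ disjoint meridians with connected complement. In this section we prove our main technical result.

\begin{theorem}\label{thm:structure}
Let $g\geq3$ and let $\D=\{\alpha_1,\dots,\alpha_g\}$ be a cut system. Then $\HI_g$ is generated by $K(\alpha_1),\dots,K(\alpha_g)$. In particular, $\HI_g$ is finitely generated.
\end{theorem}

Write $N(\D)=\langle K(\alpha_1),\dots,K(\alpha_g)\rangle$. A \emph{slide} replaces one curve of $\D$ by its band sum with another, along a path that otherwise misses $\D$. We use three classical facts; see \cite{Hensel} for background.
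\begin{itemize}
\item Any two cut systems are related by slides and isotopy.
\item The map $\Hb_g\to\Out(\pi_1V_g)$ is onto, and its kernel $L$ is generated by twists about meridians \cite{Luft}.
\item The kernel of $\Out(\pi_1V_g)\to\GL(g,\Z)$ is normally generated by the automorphism that conjugates one free generator by a second and fixes the rest \cite{Magnus}.
\end{itemize}

\begin{lemma}\label{lem:slide}
If $\gamma$ is a band sum of $\alpha_1$ and $\alpha_2$ along a path that otherwise misses $\D$, then $K(\gamma)\leq N(\D)$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop:criterion} to $\Sigma=S_\gamma$ and $Q=K(\gamma)\cap N(\D)$.

First, $Q$ contains every $f\in K(\gamma)$ that fixes $\alpha_2$. Indeed, $\gamma$ and $\alpha_1$ are isotopic in $S_{\alpha_2}$, so $\cut_{\alpha_2}(f)$ lies in $K_{S_{\alpha_2}}(\gamma)=K_{S_{\alpha_2}}(\alpha_1)$, and Lemma \ref{lem:lift} applies. In the same way $Q$ contains every element of $K(\gamma)$ that fixes $\alpha_1$.

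In $\Sigma$, the curves $\alpha_1$ and $\alpha_2$ bound an annulus containing one marked point, say $p$. Choose disjoint arcs $\eta$ and $\zeta$ such that $\eta$ crosses $\alpha_1$ once, $\zeta$ crosses $\alpha_2$ once, and they have no other intersections with $\D$. The element $B(\eta,\zeta)$ fixes $\alpha_3,\dots,\alpha_g$. Cutting and capping along these curves turns $\Sigma$ into a torus, in which the two curves defining $B(\eta,\zeta)$ bound an annulus containing neither $p$ nor $q$. So $B(\eta,\zeta)\in Q$ by Lemma \ref{lem:surgery}.

Suppose that an arc $\xi$ misses $\alpha_2$. By the first step, $t_\xi\in Q$ and $E(\xi)$ contains $\pi_1(\Sigma\setminus\alpha_2,p)$. So $\xi$ is good provided that $E(\xi)$ contains a loop crossing $\alpha_2$ exactly once. Using $B(\eta,\zeta)$, we see that $\eta$ is good. By symmetry $\zeta$ is good. Then \eqref{eq:share} shows that every arc that misses $\alpha_2$ and is disjoint from $\zeta$ is good.

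Extend the dual pair $(\alpha_1,\eta\cup\zeta)$ to a basis whose other pairs miss $\alpha_2$, and choose a diagonal of one of those other pairs. The curve $\eta\cup\zeta$ is half-good relative to $\eta$. By Lemma \ref{lem:theta} and the note after it, each of the other chosen curves has an orientation represented by an arc that misses $\alpha_2$ and is disjoint from $\zeta$. So the basis is complete, and $Q=K(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
The inverse of a slide is a slide, so by Lemma \ref{lem:slide} the group $N=N(\D)$ does not depend on $\D$. It is therefore normal in $\Hb_g$. Dragging both feet of the first $1$-handle together over the second gives an element of $N$ that induces the Magnus automorphism. Hence $N\leq\HI_g\leq LN$.

Let $L(\D)$ be the group generated by the twists about all curves that can be made disjoint from $\D$. These curves are meridians. Lemma \ref{lem:surgery} gives
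\begin{equation}\label{eq:planar}
L(\D)\cap\I(S_g)\leq N.
\end{equation}
The image of $L(\D)$ in $\Sp(2g,\Z)$ lies in the group $U$ of matrices that fix the kernel of $H_1(S_g)\to H_1(V_g)$ pointwise. This is the additive group of symmetric integer $g\times g$ matrices. It is generated by the transvections in the classes $[\alpha_i]$ and $[\alpha_i]\pm[\alpha_j]$, with any one choice of sign for each pair $i<j$.

Let $\D'$ be obtained from $\D$ by a slide with new curve $\gamma$. Every $\alpha_i$ has a side that does not face the pair of pants cut off by $\gamma$. Band sums of these sides show that $L(\D)\cap L(\D')$ maps onto $U$. By \eqref{eq:planar},
\[
L(\D)N=\bigl(L(\D)\cap L(\D')\bigr)N=L(\D')N.
\]
So $L(\D)N$ does not depend on $\D$ either. Every meridian misses some cut system, and thus $\HI_g\leq LN= L(\D)N$. A final application of \eqref{eq:planar} gives $\HI_g=N$. Each $K(\alpha_i)$ is finitely generated by Proposition \ref{prop:criterion}.
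\end{proof}

\section{Sharpening to the least number of elements}

In this section we complete the proof of Theorem \ref{thm:main}. We first need one more way of finding loops in $E(\zeta)$.

Return to the setting of Section 3. Choose a disk containing $\eta$ with $p$ in its interior and $q$ on its boundary, and let $R$ be the closure of its complement. Then $F=\pi_1(R,q)$, and the boundary loop $t\in F$ is $t_\eta^{\pm1}$. By the Dehn--Nielsen--Baer theorem, $\Mod(R)$ is the group of automorphisms of $F$ that fix $t$. The subgroup $\Pi(\eta)$ consists of those that become inner modulo $t$, and it acts on $F$ by conjugation in $P$.

Call free generators $a_1,b_1,\dots,a_h,b_h$ of $F$ \emph{standard} if $t=[a_1,b_1]\cdots[a_h,b_h]$, where $[a,b]=aba^{-1}b^{-1}$. Each $[a_k,b_k]$ is then a simple loop bounding a handle. By change of coordinates, two such loops whose handles are isotopic in $\Sigma$ differ by an element of $\Pi(\eta)$. Call a handle \emph{good} if these loops lie in $Q$.

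\begin{lemma}\label{lem:handle}
Let $\zeta$ represent a nonseparating curve $c$ that lies in a good handle $Z$. Then $E(\zeta)$ contains the conjugate of $\pi_1(Z)$ that contains $\zeta\eta^{-1}$.
\end{lemma}

\begin{proof}
We may replace $\zeta$ by any arc representing $c$. So we may choose standard generators for which $a=a_1$ and $b=b_1$ span $Z$, and $\zeta=b(\eta)$. Put $u=t^{-1}a$, and define an endomorphism $\psi$ of $F$ by
\[
\psi(a)=a,\qquad \psi(b)=uba^{-1},\qquad \psi(x)=uxu^{-1}\ \text{ for the other generators $x$}.
\]
It conjugates $u^{-1}=ba^{-1}b^{-1}[a_2,b_2]\cdots[a_h,b_h]$ by $u$, so it fixes $u$ and $t$. It follows that $\psi$ is onto, and so is an automorphism. Modulo $t$ it is conjugation by $a$. Hence $\psi\in\Pi(\eta)$ and $\rho(\psi)=a^{\pm1}$, where we base loops at $p$ by means of $\eta$. In $P$ we have
\[
b\psi b^{-1}=b\,\psi(b)^{-1}\psi=[a,b]^{-1}\,t\,\psi.
\]
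The left side lies in $\Pi(\zeta)$ and the right side lies in $Q$. So $a\in E(\zeta)$. Also $b\in E(\zeta)$ by \eqref{eq:share}.
\end{proof}

\begin{proposition}\label{prop:upper}
For $g\geq3$, the group $\HI_g$ is generated by $7\binom{g+1}{3}-1$ elements.
\end{proposition}

\begin{proof}
Extend a cut system to a basis $(\alpha_1,\beta_1),\dots,(\alpha_g,\beta_g)$ of $S_g$, with disjoint handles $Y_1,\dots,Y_g$. Let $N_i=\langle K(\alpha_1),\dots,K(\alpha_i)\rangle$ and $N_0=1$. We fix $i$ and count the elements of $K(\alpha_i)$ that must be added to $N_{i-1}$ to generate $N_i$.

Let $\Sigma=S_{\alpha_i}$, and let $\eta$ be the arc given by $\beta_i$. At each stage, $Q$ denotes the intersection of $K(\alpha_i)$ with the group generated so far. The pairs $(\alpha_k,\beta_k)$ with $k\neq i$ form a basis of $\Sigma$. Call the curves $\alpha_j$ with $j<i$ \emph{old}, and call the other $n=2g-1-i$ curves of this basis \emph{new}.

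\smallskip
\emph{Step 1: making $\eta$ good.} The group $\Pi(\eta)$ is generated by $t_\eta=T_{\partial Y_i}$ and one push along each curve of the basis. We choose the pushes along $\alpha_k$ and $\beta_k$ to miss $Y_l$ for $l\neq i,k$. The push along an old curve $\alpha_j$ has the form $T_cT_{\alpha_j}^{-1}$, where $c$ is a band sum of $\alpha_j$ and $\partial Y_i$. It has the same image as $t_\eta$ under $\cut_{\alpha_j}$, so it lies in $K(\alpha_j)t_\eta$. Thus $n+1$ added elements suffice.

Fewer are needed for the last two values of $i$. The pushes along $\alpha_k$ and $\beta_k$ become trivial after cutting and capping along all $\alpha_l$ with $l\neq i,k$, since their two curves become parallel. For $i=g-1$, Lemma \ref{lem:surgery} therefore supplies the pushes along $\alpha_g$ and $\beta_g$, and $n-1$ elements suffice. For $i=g$ it supplies all of the pushes and also $t_\eta$, and we add nothing.

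\smallskip
\emph{Step 2: making the handles good.} Choose standard generators adapted to the handles $Y_k$ with $k\neq i$, and let $s_k\in K(\alpha_i)$ be the commutator that encircles $Y_k$. It fixes $\alpha_k$. Cutting and capping turns $Y_k$ into a disk, so $\cut_{\alpha_k}(s_k)$ is a power of $T_{\alpha_i}$. This power is a Torelli element, so it is trivial. Hence $s_k\in N_{i-1}$ for $k<i$. The product of all the $s_k$ is $t\in Q$. So we need to add $g-i-1$ of them if $i<g$, and none if $i=g$.

\smallskip
\emph{Step 3: the old curves are now half-good.} Let $j<i$. Let $w$ be a push of $q$ along a simple loop that is parallel to $\alpha_j$, misses $\alpha_j$, and meets $\eta$ only at $q$. Then $\zeta=w(\eta)$ represents an orientation of $\alpha_j$. Lift $w$ to $\ker(\cut_{\alpha_i})$. The lift fixes $\alpha_j$, and $\cut_{\alpha_j}(w)$ is a power of $T_{\alpha_i}$. So for every $\psi\in\Pi(\eta)$ that fixes $\alpha_j$, the commutator $w\psi w^{-1}\psi^{-1}$ lies in $K(\alpha_j)$, and hence $w\psi w^{-1}\in Q\cap\Pi(\zeta)$. It follows that $t_\zeta\in Q$ and that $E(\zeta)$ contains $\pi_1(\Sigma\setminus\alpha_j,p)$. Lemma \ref{lem:handle} provides a loop in $E(\zeta)$ that crosses $\alpha_j$ once. So $\zeta$ is good.

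\smallskip
\emph{Step 4: making the new curves half-good.} Orient the basis, giving the old curves good orientations. We claim that its $2h$ curves are represented by pairwise disjoint arcs which, together with $\eta$, have a disk as their complement. For a model, draw $\eta$ in a sphere, and above it draw $h$ nested bands from $p$ to $q$. In each band draw two arcs that cross once, and remove the crossing by attaching a tube. These arcs represent an oriented basis and have the stated complement. The claim follows by change of coordinates.

For each of the $n$ arcs $\zeta$ representing a new curve, add $t_\zeta$. For each two of them, $\zeta$ and $\xi$, that do not come from the same dual pair, add $B(\zeta,\xi)$. This is $n+\binom n2-(g-i)$ elements. Let $\zeta$ represent a new curve. Then $E(\zeta)$ contains $\xi\zeta^{-1}$ for each of the other $2h$ arcs $\xi$. This holds by \eqref{eq:share} if $\xi$ is $\eta$ or represents an old curve, by Lemma \ref{lem:handle} if $\xi$ is the partner of $\zeta$, and by construction otherwise. These loops generate $\pi$, so $\zeta$ is good.

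\smallskip
\emph{Step 5: a diagonal.} A diagonal of one of the pairs is now spanning, by Lemma \ref{lem:span}. Adding one twist makes it half-good. By Proposition \ref{prop:criterion}, we have generated $N_i$.

\smallskip
For $i\leq g-2$ we have added $2n+1+\binom n2=\binom{n+2}{2}$ elements. For $i=g-1$ we have added $\binom{n+2}{2}-2$, and for $i=g$ we have added $\binom{n+2}{2}-(g-1)$. Since $N_g=\HI_g$ by Theorem \ref{thm:structure}, the total is
\[
\sum_{m=g+1}^{2g}\binom m2-(g+1)=\binom{2g+1}{3}-\binom{g+1}{3}-g-1=7\binom{g+1}{3}-1.\qedhere
\]
\end{proof}

The lower bound is a routine calculation with the Birman--Craggs--Johnson homomorphism. Let $\Omega$ be the affine space of quadratic refinements of the mod $2$ intersection form of $S_g$. A mod $2$ homology class $x$ defines an affine function $\bar x$ on $\Omega$ by evaluation, and $\overline{x+y}=\bar x+\bar y+x\cdot y$.

\begin{theorem*}[Johnson \cite{JohnsonBCJ}]
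Let $g\geq3$. There is a homomorphism $\sigma$ from the Torelli group of $S_g$ relative to a disk onto the $\Z/2$-vector space of polynomial functions of degree at most $3$ on $\Omega$, which has dimension $\binom{2g+1}{3}+2g+1$. Restricting to the forms of Arf invariant zero gives a homomorphism from $\I(S_g)$ onto a space of dimension $\binom{2g+1}{3}$. The twist about the boundary of a handle with dual pair $(a,b)$ maps to $\bar a\bar b$. A bounding pair map whose curves have class $c$ and bound a subsurface of genus one containing this handle maps to $\bar a\bar b(\bar c+1)$.
\end{theorem*}

\begin{proposition}\label{prop:lower}
For $g\geq3$, the rank of $\HI_g$ is at least $7\binom{g+1}{3}-1$ and the rank of $\HI_g^1$ is at least $7\binom{g+1}{3}+2g$.
\end{proposition}

\begin{proof}
Let $a_k,b_k$ be the classes of $\alpha_k,\beta_k$, and let $b$ be a curve crossing $\alpha_i$ once. The elements that Johnson's theorem associates with the pair $(\alpha_i,b)$ extend over $V_g$. Their images span the functions $\bar a_i\bar b\ell$ with $\ell$ affine. We may take $b$ in any of the classes $b_i$, $b_i+a_j$, $b_i+b_j$, and $b_i+a_j+b_j$ with $j\neq i$. The resulting functions $\bar b$ span a space containing $\bar b_i$, all $\bar a_j$ and $\bar b_j$, and $1$.

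So the image of either group contains every monomial of degree at most $3$ that involves some $\bar a_i$. There are $1+g+\binom{g+1}{3}$ other squarefree monomials of degree at most $3$. Subtracting this number from the two dimensions gives the two bounds.
\end{proof}

Propositions \ref{prop:upper} and \ref{prop:lower} prove Theorem \ref{thm:main}. For $g=2$, Mess \cite{Mess} showed that $H_1(\I(S_2))$ is free abelian on the classes of the separating twists, with one basis element for each homology splitting. Separating meridians induce infinitely many splittings, so $\HI_2$ is not finitely generated.

\section{Results for related groups}

In this section we derive the remaining two theorems from Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:related}]
The kernel of $\HI_{g,*}\to\HI_g$ is $\pi_1(S_g)$, which has rank $2g$, and the kernel of $\HI_g^1\to\HI_{g,*}$ is cyclic. This gives both upper bounds. Proposition \ref{prop:lower} gives the lower bound for $\HI_g^1$, and hence the one for $\HI_{g,*}$. The kernel of the action on $H_1(V_g;\Z)$ contains $\HI_g$ with quotient $U\cong\Z^{g(g+1)/2}$, so it is finitely generated.
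\end{proof}

The \emph{commuting graph} of a subset of a group has an edge between each two elements that commute. We use the following consequence of the work of Bieri, Neumann, and Strebel \cite{BNS}; see \cite{CEP}. Let $G$ be finitely generated and let $[G,G]\leq M\leq G$. Suppose that for each nonzero homomorphism $\chi\colon G/M\to\R$, there is a finite generating set of $G$ with connected commuting graph on which $\chi$ is nowhere zero. Then $M$ is finitely generated.

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Arrange the handles $Y_1,\dots,Y_g$ so that a rotation $r$ of $V_g$ permutes them cyclically. Let $W_j$ be the subsurface of genus two obtained by joining $Y_j$ to $Y_{j+1}$ with a short band, with indices modulo $g$. Suzuki \cite{Suzuki} showed that $\Hb_g$ is generated by $r$ and elements supported in $W_1$.

Let $x_1$ be a push of $Y_1$ along $\beta_2$ inside $W_1$, let $x_{j+1}=rx_jr^{-1}$, and let $\X$ be the conjugacy class of $x_1$ in $\Hb_g$. By change of coordinates in $V_g$, the class $\X$ contains every push of $Y_i$ along a curve that crosses some $\alpha_k$ with $k\neq i$ exactly once.

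The set $\X$ generates $\HI_g$. This is due to Omori \cite{Omori}, and we can also see it directly. Let $\eta$ be the arc given by $\beta_i$. The pushes of $\eta$ along the curves $\beta_k$ and $T_{\alpha_k}(\beta_k)$ generate $\Pi(\eta)$ modulo $t_\eta$. The lantern relation for two of the $\beta_k$ and their band sum gives $t_\eta$. Now apply Lemma \ref{lem:braid} and Theorem \ref{thm:structure}.

Next, the commuting graph of $\X$ is connected. Let $x'$ be a push of $Y_3$ along $\beta_2$ inside $W_2$, approaching $\beta_2$ from the side not used by $x_1$. Then $x'$ commutes with $x_1$. Since $g\geq4$, it also commutes with $x_g$. Conjugating by powers of $r$, we see that all $x_j$ lie in one component. This component is preserved by $r$, and also by the elements supported in $W_1$, since they commute with $x_3$. So it is all of $\X$. By Theorem \ref{thm:main}, some finite subset $X\subset\X$ generates $\HI_g$, and we may enlarge $X$ so that its commuting graph is connected.

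The group $\mathcal K_g$ is the kernel of the Johnson homomorphism $\tau\colon\I(S_g)\to(\wedge^3H)/H$, where $H=H_1(S_g;\Z)$, and $\tau$ is equivariant under $\Mod(S_g)$ \cite[Section 6.6]{Primer}. Let $\chi\colon\HI_g\to\R$ be a nonzero homomorphism that vanishes on $\Hb_g\cap\mathcal K_g$. Write $\chi=\lambda\circ\tau$ with $\lambda$ linear.

Let $\Hb_g^+$ be the subgroup acting on $H_1(V_g)$ with determinant $1$. Its image in $\Sp(2g,\Z)$ is $U\rtimes\SL(g,\Z)$, whose Zariski closure is irreducible. The half twist of $Y_3$ has determinant $-1$ and commutes with $x_1$, so $\Hb_g^+$ acts transitively on $\X$. Therefore, for each $x\in X$, the polynomial function
\[
f_*\longmapsto\lambda(f_*\tau(x))=\chi(fxf^{-1})
\]
is not identically zero on the image of $\Hb_g^+$. By irreducibility, some $f$ makes all of these functions nonzero at once. The generating set $fXf^{-1}$ satisfies the criterion above.
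\end{proof}

\section{Further questions}

The proof of Theorem \ref{thm:kernel} uses two disjoint subsurfaces of genus two, and so says nothing in genus three.

\begin{question}
Is $\Hb_3\cap\mathcal K_3$ finitely generated?
\end{question}

The proof of Theorem \ref{thm:structure} uses only that any two cut systems are connected by slides. The relations among slides should give relations among the groups $K(\alpha)$.

\begin{question}
For which $g$ is $\HI_g$ finitely presented?
\end{question}

Finally, Proposition \ref{prop:criterion} makes no reference to a handlebody. It applies to any nonseparating compressing disk in a $3$-manifold whose boundary component has genus at least three.

\begin{problem}
Determine the compression bodies for which the group of Torelli elements of the outer boundary that extend over the compression body is finitely generated.
\end{problem}

\end{document}
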